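# A regularity result for Kolmogorov systems and pathwise uniqueness for some scaling-critical SPDEs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove strong existence and pathwise uniqueness for the surface quasi-geostrophic equation
$$\partial_t\omega+\gamma\,u\cdot\nabla\omega=\Delta\omega+\sqrt2\,(-\Delta)^{1/2}\xi,\qquad u=\nabla^\perp(-\Delta)^{-1/2}\omega,$$
on the two-dimensional torus, where $\xi$ is a space-time white noise and $|\gamma|$ is small but fixed. The equation is singular and its scaling leaves $\gamma$ unchanged, so regularity structures and paracontrolled calculus do not apply. For initial laws with a bounded density with respect to white noise, the Galerkin approximations converge in mean square, and their limit is the only energy solution driven by $\xi$. Solutions also synchronise exponentially fast. The same holds for a class of quadratic equations with this scaling. The main tool is a new estimate, uniform in the cutoff, for the Kolmogorov system solved by $\mathbb E[D\phi_t\otimes D\phi_t]$, where $\phi_t$ is an observable of the solution. The estimate closes when this tensor is considered together with its first and second curls.

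## 1. Introduction

We study strong solutions of critical stochastic equations of the form
$$d\omega_k=-|k|^2\omega_k\,dt+B_k(\omega)\,dt+\sqrt2\,|k|\,dW_k,\qquad B_k(\omega)=\sum_{p+q=k}V(p,q)\,\omega_p\omega_q. \tag{1.1}$$
The unknowns are the Fourier coefficients of a real mean-zero distribution on $\mathbb T^2$, and $W$ is a cylindrical Wiener process on $L^2$. The nonlinearity formally conserves the $L^2$ norm (Hypothesis 1), so the spatial white noise $\mu$ is formally invariant. We assume that
$$|V(p,q)|\le\beta\,\frac{|p+q|^2}{|p|\vee|q|} \tag{1.2}$$
for some $\beta>0$.

The series defining $B_k$ may diverge in $L^2(\mu)$, and only its time integral has a meaning. We therefore use energy solutions, defined in Section 1.1. We write $\omega^n$ for the Galerkin approximation with the same initial datum and noise.

**Theorem 1.** *There is an absolute constant $\beta_0>0$ such that the following holds under Hypothesis 1 with $\beta\le\beta_0$. Let $\omega(0)$ be $\mathcal F_0$-measurable, with a law having a bounded density with respect to $\mu$.*

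*(i) There is an energy solution $\omega$ of (1.1), adapted to the completed filtration generated by $\omega(0)$ and $W$, such that for all $k$ and $T$*
$$\lim_{n\to\infty}\mathbb E\sup_{t\le T}|\omega^n_k(t)-\omega_k(t)|^2=0.$$

*(ii) Every energy solution with the same initial datum and noise is indistinguishable from $\omega$. In particular, the limit does not depend on the choice of cutoff.*

The main example is the surface quasi-geostrophic (SQG) equation of the abstract; see Section 2. On the plane it is invariant in law under $\omega(t,y)\mapsto\lambda\omega(\lambda^2t,\lambda y)$, with the same $\gamma$. Thus the nonlinearity does not weaken at small scales. It also survives in the limit, which is not Gaussian (Remark 5). To our knowledge, Theorem 1 is the first pathwise uniqueness result for a scaling-critical singular SPDE with fixed coupling and non-Gaussian solutions.

Our starting point is the work of Priola [19] on
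$$dX=AX\,dt+(-A)^{1/2}F(X)\,dt+dW.$$
This equation is called critical there because the drift uses all the smoothing of the Kolmogorov equation. Uniqueness in law is proved for locally Hölder $F$ in the corrected version [20]; the sup-norm estimate behind the original statement was disproved in [7]. For pathwise uniqueness with irregular drifts, see [1, 2, 6]. In all these works the drift is a function on the state space. Equation (1.1) has the same form on $\dot H^{-1}(\mathbb T^2)$, with $A=\Delta$ and $F=(-\Delta)^{-1/2}B$. Now, however, $F$ is quadratic and is not defined at fixed times.

The pathwise theories [12, 15] for singular equations require subcriticality; see [8] for a subcritical SQG equation. Energy solutions were introduced in [9, 13], and uniqueness in law was obtained through the generator in [14]. The closest earlier result is that of Gräfner, Perkowski and Popat [10]. It gives uniqueness in law for bilinear equations with a Gaussian invariant measure, including scaling-critical ones.

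Uniqueness in law does not say whether the solution is determined by the noise, and at criticality this can fail. The critical stochastic heat flow [5] is independent of the noise used to construct it [11]. For the two-dimensional Burgers equation the coupling must be sent to zero, and the limit is Gaussian [4]. For other parameters of the singular SQG equation, convex integration gives infinitely many strong solutions [16].

To prove Theorem 1 we first establish a regularity result. Let $f$ be a real polynomial, and let $\phi_t(x)=f(\omega^n(t,x))$, where $x$ is the initial datum. We show that
$$\int_0^t\!\!\int\sum_k|k|^2\,\mathbb E|D_k\phi_s|^2\,d\mu\,ds\le c_f\sqrt t\qquad\text{uniformly in }n. \tag{1.3}$$
The square is inside the expectation. With the square outside, the bound would follow from the energy identity for the Kolmogorov equation.

The tensor $M=\mathbb E[D\phi_t\otimes D\phi_t]$ solves a closed linear system. We take this idea from the finite-dimensional work [3]. A direct Sobolev estimate for $M$ does not close here: with a weight $|k|^s$, transfer to high modes asks for $s<1$, and transfer back asks for $s>1$. Our main observation is that the second transfer only involves the curl of $M$, which admits a stronger weight. After two curls the procedure stops, by the Bianchi identity.

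Section 3 proves (1.3). In Section 4 we use it to control the remainder in the Wiener chaos expansion. This criterion for strong solutions goes back to Veretennikov and Krylov [22]; see also [17]. Section 5 proves pathwise uniqueness, and Section 6 proves synchronisation. Section 1.2 and Lemma 11 adapt arguments of [10, 14, 21]. They are included for completeness, with no claim of novelty.

**Remark 2.** The smallness of $\beta$ is used only to obtain Theorem 9. We do not know whether it can be removed. We suspect that for large coupling the solution, although unique in law, is not a function of the noise. We do not treat initial laws that are singular with respect to $\mu$.

### 1.1. Notations and preliminaries

Indices run over $\mathbb Z^2\setminus\{0\}$, and terms containing a zero index are omitted. We write $a\lesssim b$ if $a\le cb$ for an absolute constant $c$. Subscripts, as in $c_k$, indicate further dependence. Outside Section 3 and Proposition 4, subscripted constants may also depend on $\beta$ and on the cutoff function, but never on $n$.

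**Hypothesis 1.** *The function $V$ is real, satisfies (1.2), and*
$$V(p,q)=V(q,p)=V(-p,-q),\qquad V(p,q)+V(q,r)+V(r,p)=0\ \text{ if }p+q+r=0. \tag{1.4}$$

The state space $E$ consists of the complex sequences with $x_{-k}=\bar x_k$. The measure $\mu$ is the centred Gaussian measure on $E$ with $\int x_kx_l\,d\mu=1_{k+l=0}$. The process $W$ is an $E$-valued $(\mathcal F_t)$-Wiener process with $d\langle W_k,W_l\rangle=1_{k+l=0}\,dt$.

Fix an even, compactly supported function $\chi:\mathbb R^2\to[0,1]$ equal to $1$ near the origin, and set
$$V^n(p,q)=\chi(p/n)\,\chi(q/n)\,\chi((p+q)/n)\,V(p,q).$$
Then $V^n$ satisfies Hypothesis 1 with the same $\beta$. Replacing $V$ by $V^n$ in (1.1) defines $B^n$ and $\omega^n$.

We write $\langle f,g\rangle=\int\bar fg\,d\mu$, and $\|\cdot\|$ for the associated norm. Let $D_k=\partial/\partial x_k$, so that $D_kx_l=1_{k=l}$. Gaussian integration by parts gives
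$$x_k=D_k^*+D_{-k},\qquad D_kD_l^*-D_l^*D_k=1_{k=l}. \tag{1.5}$$
Set
$$\mathcal N=\sum_kD_k^*D_k,\qquad L_0=-\sum_k|k|^2D_k^*D_k,\qquad\nabla f=(\sqrt2\,|k|D_kf)_k.$$
Both $\mathcal N$ and $L_0$ are diagonal in the Hermite basis.

Polynomials depend on finitely many modes. Let $\mathcal H^1$ and $\mathcal H_*$ be their completions under
$$\|f\|_1^2=\|f\|^2+\|\nabla f\|^2,\qquad\|f\|_*=\|(1+\mathcal N)^{1/2}f\|_1,$$
and let $\mathcal H^{-1}$ be the dual of $\mathcal H^1$. For $p+q=k$, the monomials $x_px_q$ associated with distinct unordered pairs are orthogonal eigenfunctions of $L_0$. Hence (1.2) gives
$$\|B^n_k\|\le c_k\sqrt{\log(n+1)},\qquad\|B_k^n-B_k^m\|_{-1}\le c_k/m\quad(n\ge m). \tag{1.6}$$

An *energy solution* of (1.1) is an adapted $E$-valued process with continuous coordinates that has the following properties for every $T$.

- **(E1)** The law of $\omega(t)$ is at most $c_T\,\mu$ for $t\le T$.
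- **(E2)** If $g$ is a finite sum of polynomials multiplied by functions in $L^2(0,T)$, then
$$\mathbb E\Big|\int_0^Tg(s,\omega(s))\,ds\Big|^2\le c_T\int_0^T\|g(s)\|_{-1}^2\,ds.$$
- **(E3)** For all $k$ and $t$, almost surely,
$$\omega_k(t)=\omega_k(0)-|k|^2\int_0^t\omega_k\,ds+\mathcal A_k(t)+\sqrt2\,|k|W_k(t),\qquad\mathcal A_k(t)=\lim_n\int_0^tB_k^n(\omega(s))\,ds.$$

By (E2) and (1.6), the limit in (E3) exists in $L^2(\mathbb P)$ and does not depend on $\chi$. Conditions (E1) and (E2) are the usual incompressibility and Itô-trick bounds of the theory [13, 14].

### 1.2. The Galerkin semigroups and their limit

Let $S$ be a finite symmetric set of indices containing the support of $\chi(\cdot/n)$. The modes of $\omega^n$ in $S$ solve a closed SDE, and the other modes are Ornstein–Uhlenbeck processes. We have $\sum_kD_kB_k^n=0$ and, by (1.4), $\sum_k\bar x_kB_k^n(x)=0$. Thus $G^n=\sum_kB^n_kD_k$ is skew-symmetric in $L^2(\mu)$, and $\mu$ is invariant.

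Itô's formula for $(1+\sum_{k\in S}|\omega_k^n|^2)^{1/2}$ gives a drift bounded from above and a martingale whose bracket has a bounded rate. Hence $\sup_{t\le T}|\omega^n(t,x)|$, with the norm taken over $S$, has exponential moments of every order, growing at most exponentially in $|x|$. The derivatives of the flow in $x$ solve linear equations with coefficients affine in $\omega^n$. Their moments therefore also grow at most exponentially in $|x|$. This justifies, for fixed $n$, the Kolmogorov equations and integrations by parts used below.

Let $P_t^n$ be the transition semigroup, whose generator is $L_0+G^n$. For polynomial $f$,
$$f(\omega^n(t))=P_t^nf(\omega(0))+\int_0^t\nabla P^n_{t-s}f(\omega^n(s))\cdot dW(s), \tag{1.7}$$
$$\|P_t^nf\|^2+\int_0^t\|\nabla P_s^nf\|^2\,ds=\|f\|^2. \tag{1.8}$$
When $\omega(0)\sim\mu$, both identities extend by density to $f\in L^2(\mu)$.

**Lemma 3.** *If $\omega(0)\sim\mu$, then $\omega^n$ satisfies (E1) and (E2) uniformly in $n$.*

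*Proof.* Stationarity gives (E1). Put $v_s=\int_s^TP^n_{r-s}g(r)\,dr$. By the Markov property, the left side of (E2) equals $2\operatorname{Re}\int_0^T\langle g(s),v_s\rangle\,ds$. Moreover $v_T=0$ and
$$-\tfrac d{ds}\|v\|^2+\|\nabla v\|^2=2\operatorname{Re}\langle v,g\rangle.$$
Gronwall's lemma gives $\int_0^T\|v\|_1^2\le c_T\int_0^T\|g\|_{-1}^2$, which proves (E2). ∎

**Proposition 4.** *Let $\beta$ be arbitrary.*

*(i) We have $\|G^nf\|_{-1}\lesssim\beta\|f\|_*$. For each $f\in\mathcal H_*$, $G^nf$ converges in $\mathcal H^{-1}$ to a limit $Gf$.*

*(ii) For polynomial $f$, $P^n_\cdot f$ converges in $C([0,T];L^2(\mu))\cap L^2(0,T;\mathcal H^1)$. The limit $P_\cdot f$ belongs to $L^2(0,T;\mathcal H_*)$ and solves $\partial_tP_tf=(L_0+G)P_tf$ in $L^2(0,T;\mathcal H^{-1})$.*

*Proof.* (i) Expand $x_px_q$ using (1.5). By (1.4), the term with three derivatives vanishes and
$$G^n=G^n_+-(G_+^n)^*,\qquad G_+^n=\sum_{p,q}V^n(p,q)\,D_p^*D_q^*D_{p+q}.$$
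By (1.2),
$$\sum_{p+q=k}\frac{V^n(p,q)^2}{|p|^2+|q|^2}\lesssim\beta^2|k|^2.$$
The Cauchy–Schwarz inequality then gives
$$|\langle g,G^n_+f\rangle|\le\sum_{p,q}|V^n(p,q)|\,\|D_pD_qg\|\,\|D_{p+q}f\|\lesssim\beta\,\|\nabla\mathcal N^{1/2}g\|\,\|\nabla f\|. \tag{1.9}$$
Since $\mathcal NG^n_+=G^n_+(\mathcal N+1)$, the number operator can be moved from $g$ to $f$. This proves the bound.

For polynomial $f$, $(G^n_+)^*f$ is eventually constant. The same computation with $V^n-V^m$, together with dominated convergence, shows that $G^n_+f$ is Cauchy in $\mathcal H^{-1}$. We conclude by density.

(ii) The function $u^n=P^n_\cdot f$ satisfies
$$\tfrac d{dt}\langle u^n,\mathcal Nu^n\rangle=-\|\nabla\mathcal N^{1/2}u^n\|^2+2\operatorname{Re}\langle u^n,G_+^nu^n\rangle.$$
By (1.8) and (1.9), $(u^n)$ is bounded in $L^2(0,T;\mathcal H_*)$. Let $u$ be a weak limit point.

Testing against polynomials, and using skew-symmetry and (i), we find $\partial_tu=(L_0+G)u\in L^2(0,T;\mathcal H^{-1})$ and $u(0)=f$. In particular, $u$ is continuous in $L^2(\mu)$. The difference $z=u^n-u$ satisfies
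$$\tfrac d{dt}\|z\|^2+\|\nabla z\|^2=2\operatorname{Re}\langle z,(G^n-G)u\rangle.$$
By (i), $(G^n-G)u\to0$ in $L^2(0,T;\mathcal H^{-1})$. Gronwall's lemma finishes the proof. ∎

By (1.8), the convergence in (ii) extends to every $f\in L^2(\mu)$, and (1.8) also holds for $P_t$.

**Remark 5.** If $V\not\equiv0$, the stationary solution in Theorem 1 is not a Gaussian process. Otherwise $P_tx_k=\mathbb E[\omega_k(t)\mid\omega(0)=x]$ would be linear, say $\sum_ja_j(t)x_j$. The degree-two part of the equation in Proposition 4 would give $\sum_ja_j(t)\,Gx_j=0$ for almost every $t$. The $Gx_j$ are mutually orthogonal in $\mathcal H^{-1}$. Choosing $k$ with $Gx_k\ne0$ contradicts the continuity of $a_k$ and $a_k(0)=1$.

## 2. Examples

### 2.1. The surface quasi-geostrophic equation

Give $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$ its normalised measure, and write $p\times q=p_1q_2-p_2q_1$. The SQG equation is (1.1) with
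$$V(p,q)=\frac\gamma2\,(p\times q)\Big(\frac1{|p|}-\frac1{|q|}\Big).$$
If $p+q+r=0$, then $p\times q=q\times r=r\times p$. This gives (1.4). Moreover,
$$|p\times q|\le(|p|\wedge|q|)\,|p+q|,\qquad\big||p|-|q|\big|\le|p+q|.$$
Hence (1.2) holds with $\beta=|\gamma|/2$, and *the SQG equation is strongly well posed, in the sense of Theorem 1, for $|\gamma|\le2\beta_0$.*

For fixed $k$ and large $p$, the coefficient $V(p,k-p)$ is of order $|p|^{-1}$ in generic directions. Thus $\|B_k^n\|^2$ diverges logarithmically, and the equation is indeed singular.

### 2.2. Other active scalars

Let $u=\nabla^\perp m(D)\omega$, where the symbol $m$ is real and even and
$$|m(k)|+|k|\,|\nabla m(k)|\le|k|^{-1}\qquad(|k|\ge1/2).$$
Then $V(p,q)=\frac\gamma2(p\times q)(m(p)-m(q))$ satisfies (1.4).

To check (1.2), suppose $|p|\ge|q|$ and put $k=p+q$. If $|k|\le|p|/2$, then $|p\times q|\le|p||k|$ and
$$|m(p)-m(q)|=|m(p)-m(p-k)|\lesssim|k|/|p|^2.$$
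If $|k|>|p|/2$, then $|V(p,q)|\le|\gamma||p|\le4|\gamma||k|^2/|p|$. So Theorem 1 applies for small $|\gamma|$. Up to a constant factor, this covers anisotropic symbols $(ak_1^2+bk_2^2)^{-1/2}$ with $a,b>0$, and the finite-depth symbol $\coth|k|/|k|$.

## 3. A new regularity result

In this section we fix $n$ and write $V$ and $G$ for $V^n$ and $G^n$. Only Hypothesis 1 is used, so the constants do not depend on $n$.

Let $f$ be a real polynomial and $\phi_t(x)=f(\omega^n(t,x))$. Define
$$M_{ij}=\mathbb E[D_i\phi_t\,D_j\phi_t],\qquad C_{li,j}=D_lM_{ij}-D_iM_{lj},\qquad K_{li,pj}=D_pC_{li,j}-D_jC_{li,p}.$$
These tensors are functions of $(t,x)$ with finitely many nonzero components. The tensor $M$ is symmetric. The tensor $C$ is antisymmetric in its first pair, and $K$ is antisymmetric in each pair. Up to a constant, $K$ is the linearised curvature of $M$.

Since derivatives commute, each antisymmetric pair satisfies the Bianchi identity. Displaying only that pair, it reads
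$$D_lU_{pi}-D_pU_{li}=-D_iU_{lp},\qquad U\in\{C,K\}. \tag{3.1}$$

Put $w_\alpha(k,l)=(|k|\wedge|l|)^2(|k|\vee|l|)^\alpha$. We also use this notation with positive numbers in place of vectors. The weights of $M_{ij}$, $C_{li,j}$ and $K_{li,pj}$ are
$$w_M=w_{1/2}(i,j),\qquad w_C=w_{1/2}(l,i),\qquad w_K=w_{-3/4}(l,i)\,w_{-3/4}(p,j).$$
For $U\in\{M,C,K\}$, with multi-index $\mathbf k=(k_a)$, set
$$\mathcal Y_U=\sum_{\mathbf k}w_U^2\|U_{\mathbf k}\|^2,\qquad\mathcal E_U=\sum_{\mathbf k}w_U^2\Big(\sum_a|k_a|^2\|U_{\mathbf k}\|^2+\sum_l|l|^2\|D_lU_{\mathbf k}\|^2\Big).$$
Let $\mathcal Y$ and $\mathcal E$ be the sums of these quantities over the three tensors. For any tensor $U$, define
$$(\mathscr LU)_{\mathbf k}=\Big(L_0+G-\sum_a|k_a|^2\Big)U_{\mathbf k}+2\sum_a\sum_qV(k_a,q)\,x_q\,U_{k_1,\dots,k_a+q,\dots}. \tag{3.2}$$

**Lemma 6.** *We have*
$$\partial_tM=\mathscr LM,\qquad\partial_tC=\mathscr LC+S^C,\qquad\partial_tK=\mathscr LK+S^K,$$
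*where*
$$S^C_{li,j}=2V(l,j)M_{i,l+j}-2V(i,j)M_{l,i+j}.$$
*The source $S^K_{li,pj}$ is a fixed finite linear combination of terms $V(a,b)D_{m_1}M_{m_2m_3}$. In each term, $(a,a')$ is an ordering of $(l,i)$, $(b,b')$ is an ordering of $(p,j)$, and $(m_1,m_2,m_3)$ is an ordering of $(a+b,a',b')$.*

*Proof.* Let $\Phi_h(x)=\omega^n(h,x)$. The flow property and the chain rule give
$$M_{ij}(t+h,x)=\mathbb E\sum_{m,m'}D_i\Phi_{h,m}\,D_j\Phi_{h,m'}\,M_{mm'}(t,\Phi_h(x)).$$
The noise is additive, so $D\Phi_h$ is differentiable in $h$. The derivative of $D_i\Phi_{h,m}$ at $h=0$ is
$$-|i|^21_{i=m}+2V(i,m-i)\,x_{m-i}.$$
Differentiating at $h=0$ gives the equation for $M$.

Regard $DU$ as a tensor with one more index. From (3.2),
$$D_l(\mathscr LU)_{\mathbf k}=(\mathscr LDU)_{l\mathbf k}+2\sum_aV(l,k_a)\,U_{k_1,\dots,k_a+l,\dots}.$$
The operator $\mathscr L$ commutes with permutations of the indices. Apply the last identity to $M$ and antisymmetrise in $(l,i)$. The terms containing $V(l,i)$ cancel, leaving $S^C$.

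Next apply it to $C$. The terms containing $V(p,j)$ cancel, and $S^K_{li,pj}$ is obtained by subtracting from
$$2V(p,l)\,C_{p+l,i,j}+2V(p,i)\,C_{l,p+i,j}+D_pS^C_{li,j}$$
the same expression with $p$ and $j$ exchanged. Substituting the definitions of $C$ and $S^C$ gives the stated form. ∎

The next lemma is the central step. It estimates the last sum in (3.2), one index at a time.

**Lemma 7.** *Let $U\in\{M,C,K\}$, and single out one index position. Write $U_k$ and $w(k)$ for the component and its weight, leaving the other indices implicit. Then*
$$Q=2\operatorname{Re}\sum w(k)^2\,V(k,q)\,\langle U_k,x_qU_{k+q}\rangle,$$
*where the sum is over $q$ and all tensor indices, satisfies $|Q|\lesssim\beta\,\mathcal E$.*

*Proof.* Call the two indices of $M$ partners, and likewise the two indices of an antisymmetric pair. If $k$ has a partner $i$, put $\rho=|k|\vee|i|$. The last index of $C$ has no partner. In that case let $\rho$ be the largest length of the three indices. In all cases,
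$$\sum\rho^2w(k)^2\|U_k\|^2\le\mathcal E_U.$$

Either $w$ is constant in $k$, or it behaves like $|k|^2$ below $|i|$ and like $|k|^\alpha$ above $|i|$, with $\alpha\in\{1/2,-3/4\}$. Consequently,
$$(|a|/|b|)^{3/4}\le w(b)/w(a)\le(|b|/|a|)^2\qquad(|a|\le|b|), \tag{3.3}$$
$$\frac{w(k)}{w(p)}\le\Big(1\vee\frac{|p|}\rho\Big)^{3/4}\quad(|p|\ge|k|),\qquad\frac{w(p)}{w(k)}\le\frac{\rho^2}{|k|^2}\Big(\frac{|p|}\rho\Big)^{1/2}\quad(|p|\ge\rho). \tag{3.4}$$

Insert $x_q=D_{-q}+D_q^*$ and rename the indices. With $p=k-l$, we obtain
$$Q=2\operatorname{Re}\sum_{k,l}\Gamma\,\langle U_k,D_lU_p\rangle,\qquad\Gamma=w(k)^2V(k,-l)+w(p)^2V(p,l).$$
Hypothesis 1 gives
$$V(p,l)+V(k,-l)+V(k,-p)=0, \tag{3.5}$$
$$|V(p,l)|\le\frac{\beta|k|^2}{|p|\vee|l|},\qquad|V(k,-l)|\le\frac{\beta|p|^2}{|k|\vee|l|},\qquad|V(k,-p)|\le\frac{\beta|l|^2}{|k|\vee|p|}.$$

Call a part $\Gamma'$ of the coefficient $\Gamma$ *regular* if, for all values of the tensor indices,
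$$\sum_l\frac{\Gamma'^2}{w(k)^2w(p)^2|l|^2}\lesssim\beta^2\rho^2. \tag{3.6}$$
By the Cauchy–Schwarz inequality, a regular part contributes at most a constant times
$$\beta\sum_k\rho\,w(k)\|U_k\|\Big(\sum_l|l|^2w(p)^2\|D_lU_p\|^2\Big)^{1/2}\le\beta\,\mathcal E_U.$$

*I Step. The region $|l|\le|k|/2$.* By (3.5),
$$\Gamma=\big(w(k)^2-w(p)^2\big)V(k,-l)-w(p)^2V(k,-p).$$
Here $|p|$ and $|k|$ are comparable, and (3.3) gives $|w(k)^2-w(p)^2|\lesssim w(k)^2|l|/|k|$. Thus $|\Gamma|\lesssim\beta\,w(k)w(p)|l|$. There are $O(|k|^2)$ values of $l$, so this part is regular.

*II Step. The region $|l|>|k|/2$, $|p|\wedge|l|\le2\rho$.* Here $|p|,|l|\le3\rho$ and $|p|\le3|l|$. The summand in (3.6) is at most
$$2\beta^2\Big(\frac{w(k)^2}{w(p)^2}\frac{|p|^4}{|l|^4}+\frac{w(p)^2}{w(k)^2}\frac{|k|^4}{|l|^4}\Big).$$
By (3.3) and (3.4), this is $\lesssim\beta^2$ for $|p|\ge|k|$, and $\lesssim\beta^2(|k|/|p|)^{3/2}$ for $|p|<|k|$. Summing in two dimensions proves (3.6).

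*III Step. The far region $|p|\wedge|l|>2\rho$.* This region is symmetric in $p$ and $l$, whose lengths are comparable. Put
$$\sigma(l,p)=\tfrac12\big(V(k,-l)-V(k,-p)\big).$$
Then $\sigma$ is antisymmetric and $|\sigma|\lesssim\beta|l|$. By (3.5),
$$\Gamma=\big(w(p)^2-\tfrac12w(k)^2\big)V(p,l)+w(k)^2\sigma(l,p).$$
For the first term, (3.4) bounds the summand in (3.6) by a constant times $\beta^2(\rho/|l|)^{5/2}$. This term is therefore regular. It remains to estimate
$$Q'=\operatorname{Re}\sum_k\sum_{l\ \rm far}w(k)^2\,\sigma(l,p)\,\langle U_k,\,D_lU_p-D_pU_l\rangle.$$

*IV Step. An index of $M$, or the last index of $C$.* In these cases $D_lU_p-D_pU_l$ is a component $\tilde U_{lp}$ of the next tensor, $C$ or $K$ respectively. Denote its weight by $\tilde w$.

In the first case, $w(k)\le\rho^{5/2}$ and $\tilde w\gtrsim|l|^{5/2}$. In the second case, with $(a,b)$ the first pair,
$$\frac{w(k)}{\tilde w}=\frac{(|a|\vee|b|)^{5/4}}{w_{-3/4}(l,p)}\lesssim\Big(\frac\rho{|l|}\Big)^{5/4}.$$
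In both cases $\sum_{l\ \rm far}w(k)^2\tilde w^{-2}\lesssim\rho^2$. Hence
$$|Q'|\lesssim\beta\sum_k\rho\,w(k)\|U_k\|\Big(\sum_l|l|^2\tilde w^2\|\tilde U_{lp}\|^2\Big)^{1/2}\le\beta\,\mathcal E.$$

*V Step. An index in an antisymmetric pair $(k,i)$.* The weight is $w_\alpha(k,i)$ times a factor depending only on the indices outside the pair. We freeze those indices and omit that factor. Write $w_i=w_\alpha(k,i)$ and $\rho_i=|k|\vee|i|$.

By (3.1) and integration by parts,
$$Q'=-\operatorname{Re}\sum_{k,l}\sigma(l,p)\,\langle Z_{kl},U_{lp}\rangle,\qquad Z_{kl}=\sum_{i:\ 2\rho_i<|l|\wedge|p|}w_i^2\,D_i^*U_{ki}.$$
Therefore
$$|Q'|\lesssim\beta\Big(\sum_{k,l}|l|^2w_\alpha(l,p)^2\|U_{lp}\|^2\Big)^{1/2}\Big(\sum_{k,l}|l|^{-4-2\alpha}\|Z_{kl}\|^2\Big)^{1/2}. \tag{3.7}$$

By (1.5), any finite family $(Y_i)$ satisfies
$$\Big\|\sum_iD_i^*Y_i\Big\|^2=\sum_i\|Y_i\|^2+\sum_{i,i'}\langle D_{i'}Y_i,D_iY_{i'}\rangle.$$
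Since $\alpha>-1$,
$$\sum_{|l|>2(\rho_i\vee\rho_{i'})}|l|^{-4-2\alpha}\lesssim(\rho_i\rho_{i'})^{-1-\alpha}.$$
Also $w_i\rho_i^{-1-\alpha}=(|k|\wedge|i|)^2/\rho_i\le|i|$. Thus the last sum in (3.7) is at most a constant times
$$\sum_{k,i}|i|^2w_i^2\|U_{ki}\|^2+\sum_{k,i,i'}\big(|i'|\,w_i\|D_{i'}U_{ki}\|\big)\big(|i|\,w_{i'}\|D_iU_{ki'}\|\big).$$
Apply the Cauchy–Schwarz inequality to the second sum, and then sum over the frozen indices. This gives $|Q'|\lesssim\beta\,\mathcal E_U$. ∎

**Lemma 8.** *For $U\in\{C,K\}$, we have $\big|\sum_{\mathbf k}w_U^2\langle U_{\mathbf k},S^U_{\mathbf k}\rangle\big|\lesssim\beta\,\mathcal E$.*

*Proof.* Let $N$ be the largest length in $\mathbf k$. By the Cauchy–Schwarz inequality, it suffices to prove
$$\sum_{\mathbf k}N^{-2}w_U^2\|S^U_{\mathbf k}\|^2\lesssim\beta^2\mathcal E.$$

Fix $m$. Divide the pairs with $a+b=m$ into dyadic shells $L\le|a|\vee|b|<2L$, where necessarily $L>|m|/4$. On such a shell, $|V(a,b)|\le\beta|m|^2/L$. One of $|a|,|b|$ is comparable to $L$, and the other is at most $2L$. We also have $\sum_{|a|<2L}(L/|a|)^{3/2}\lesssim L^2$. By (3.3), a sum of squared weights over the shell is therefore at most a constant times $L^2$ times its value at $|a|=|b|=L$.

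*I Step. The source of $C$.* By antisymmetry, it suffices to consider $V(a,b)M_{i,a+b}$. The coefficient of $\|M_{im}\|^2$ is at most a constant times
$$\beta^2|m|^4\sum_{L>|m|/4}\frac{w_{1/2}(L,i)^2}{(L\vee|i|)^2}.$$
The summand grows geometrically up to $L=|i|$, and equals $|i|^4/L$ afterwards. The coefficient is thus
$$\lesssim\beta^2\frac{|m|^4|i|^4}{|m|\vee|i|}=\beta^2(|m|\vee|i|)^2\,w_{1/2}(m,i)^2.$$
The total is $\lesssim\beta^2\mathcal E_M$.

*II Step. The source of $K$.* Consider one of the terms in Lemma 6, and put $m=a+b$. Let $n_1\ge n_2\ge n_3$ be the lengths of $m,a',b'$ in decreasing order. The coefficient of $\|D_{m_1}M_{m_2m_3}\|^2$ is at most a constant times
$$\beta^2|m|^4\sum_{L>|m|/4}\frac{w_{-3/4}(L,a')^2\,w_{-3/4}(L,b')^2}{(L\vee|a'|\vee|b'|)^2}.$$
The summand grows geometrically up to $L=|a'|\vee|b'|$, and equals $|a'|^4|b'|^4L^{-5}$ afterwards. The coefficient is thus
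$$\lesssim\beta^2n_2^4n_3^4n_1^{-1}\le\beta^2n_1^2\,w_{1/2}(n_2,n_3)^2.$$

If $|m_1|=n_1$, these terms sum to at most a constant times $\beta^2\mathcal E_M$. Otherwise, by the symmetry of $M$, we may assume $|m_2|=n_1$. We then write
$$D_{m_1}M_{m_2m_3}=D_{m_2}M_{m_1m_3}+C_{m_1m_2,m_3}.$$
The first term has just been treated. The second contributes $\lesssim\beta^2\mathcal E_C$, because $w_{1/2}$ is increasing in each length and hence $w_{1/2}(n_2,n_3)\le w_{1/2}(m_1,m_2)$. ∎

**Theorem 9.** *There is an absolute constant $\beta_0>0$ such that $\mathcal Y'\le-\mathcal E$ whenever $\beta\le\beta_0$. Consequently, (1.3) holds and*
$$\int\sum_k\mathbb E|D_k\phi_t|^2\,d\mu\le c_f\,e^{-t}\qquad\text{uniformly in }n. \tag{3.8}$$

*Proof.* The operator $G$ is skew-symmetric and acts componentwise, so it does not contribute to $\mathcal Y'$. Lemmas 6–8 give
$$\tfrac12\mathcal Y'\le-(1-c\beta)\,\mathcal E$$
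with an absolute constant $c$. Take $\beta_0=1/(2c)$.

The value $\mathcal Y(0)$ is finite and depends only on $f$. Every tensor has at least two indices, so $\mathcal E\ge2\mathcal Y$. Therefore
$$\mathcal Y(t)\le e^{-2t}\mathcal Y(0),\qquad\int_0^\infty\mathcal E\,dt\le\mathcal Y(0).$$
Since $f$ is real, $\mathbb E|D_k\phi_t|^2=M_{k,-k}$. The weight of this component is $|k|^{5/2}$. Hence
$$\sum_k\int M_{k,-k}\,d\mu\le\Big(\sum_k|k|^{-5}\Big)^{1/2}\mathcal Y^{1/2},\qquad\sum_k|k|^2\int M_{k,-k}\,d\mu\le\Big(\sum_k|k|^{-3}\Big)^{1/2}\mathcal E^{1/2}.$$
The first inequality gives (3.8). Integrating the second in time gives (1.3). ∎

## 4. Proof of strong existence of Theorem 1

From now on, $\beta\le\beta_0$. The joint law of $(\omega(0),W)$ is at most a constant times its law when $\omega(0)\sim\mu$. It therefore suffices to prove part (i) for $\omega(0)\sim\mu$.

Fix $t>0$ and a real polynomial $f$. On the simplex $\Delta_r=\{0<s_1<\dots<s_r<t\}$, define
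$$F_r^n=\nabla P^n_{s_2-s_1}\nabla P^n_{s_3-s_2}\cdots\nabla P^n_{t-s_r}f.$$
There are $r$ gradients, and the values lie in $L^2(\mu;(\ell^2)^{\otimes r})$. Define $F_r$ in the same way using $P$. Iterating (1.7) gives
$$f(\omega^n(t))=\sum_{m<r}I^n_m+R^n_r, \tag{4.1}$$
where $I_0^n=P_t^nf(\omega(0))$ and
$$I_m^n=\int_{\Delta_m}P^n_{s_1}F_m^n(\omega(0))\,dW(s_1)\cdots dW(s_m),$$
$$R_r^n=\int_{\Delta_r}F_r^n(\omega^n(s_1))\,dW(s_1)\cdots dW(s_r).$$
Let $I_m$ be defined using $P$ and $F_m$. It depends only on $(\omega(0),W)$.

**Lemma 10.** *We have $I_m^n\to I_m$ in $L^2(\mathbb P)$, and*
$$\mathbb E|R_r^n|^2=\int_{\Delta_r}\|F_r^n\|^2\le\frac{c_f\sqrt t}r,\qquad\int_{\Delta_r}\|F_r\|^2\le\frac{c_f\sqrt t}r. \tag{4.2}$$

*Proof.* By (1.8), the maps $g\mapsto(\nabla P_s^ng)_{s\le t}$ are contractions from $L^2(\mu)$ into $L^2((0,t)\times\mu;\ell^2)$. They converge strongly by Proposition 4. Both properties extend to Hilbert-valued functions and are preserved under composition.

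Using the time gaps as variables, we obtain $F_r^n\to F_r$ in $L^2(\Delta_r\times\mu)$. Dominated convergence gives $P^n_{s_1}F_r^n\to P_{s_1}F_r$ in the same space. The Itô isometry proves the first assertion and the equality in (4.2).

Conditionally on $\omega(0)$, the variable $I_m^n$ belongs to the $m$th Wiener chaos. The variable $R_r^n$ is orthogonal to all chaoses of order less than $r$. Thus $(I_m^n)_m$ is the chaos expansion of $f(\omega^n(t))$.

For a Malliavin differentiable variable with chaos components $J_m$, the mean square of its derivative $\mathcal D$ is $\sum_mm\,\mathbb E|J_m|^2$ [18, Section 1.2]. Hence
$$r\,\mathbb E|R_r^n|^2\le\mathbb E\int_0^t|\mathcal D_sf(\omega^n(t))|^2\,ds.$$
The noise is additive, so
$$\mathcal D_sf(\omega^n(t))=\nabla\tilde\phi_{t-s}(\omega^n(s)),$$
where $\tilde\phi$ is defined using the increments of $W$ after time $s$. These increments are independent of $\omega^n(s)\sim\mu$. The mean square of the Malliavin derivative is therefore twice the left side of (1.3). This proves the first bound in (4.2). The second follows by letting $n\to\infty$. ∎

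**Proof of Theorem 1(i).** *I Step. Convergence.* By (4.1) and Lemma 10,
$$f(\omega^n(t))\longrightarrow\sum_{m\ge0}I_m\qquad\text{in }L^2(\mathbb P).$$
Taking the real and imaginary parts of $x_k$ for $f$, we see that $\omega_k^n(t)$ converges for every $k$ and $t$.

Put $\mathcal A_k^n(t)=\int_0^tB_k^n(\omega^n(s))\,ds$. Lemma 3 and (1.6) give, for every $m\ge1$ and $s,t\le T$,
$$\|\mathcal A_k^n(t)-\mathcal A_k^n(s)\|_{L^2(\mathbb P)}\le c_{k,T}\Big(|t-s|\sqrt{\log(m+1)}+\frac{|t-s|^{1/2}}m\Big).$$
For $n\ge m$, this follows by splitting $B_k^n=B_k^m+(B_k^n-B_k^m)$. For $n<m$, the first term suffices. Choosing $m=\lceil|t-s|^{-1/2}\rceil$ bounds the right side by $c_{k,T}|t-s|^{3/4}$.

The noise cancels in $\omega_k^n-\omega_k^{n'}$, so these differences satisfy the same increment bound. By Kolmogorov's criterion, they are bounded in $L^2(\mathbb P;C^{1/5}[0,T])$. They tend to zero at every fixed time, and hence also in $L^2(\mathbb P;C[0,T])$. The limit $\omega$ is continuous and adapted to the completed filtration of $(\omega(0),W)$.

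*II Step. The limit is an energy solution.* Each $\omega(t)$ has law $\mu$. All moments of the coordinates are bounded uniformly in $n$, so (E2) passes to the limit.

By the Galerkin equation, $\mathcal A_k^n(t)$ converges in $L^2(\mathbb P)$. For $n\ge m$,
$$\Big\|\mathcal A_k^n(t)-\int_0^tB_k^m(\omega^n(s))\,ds\Big\|_{L^2(\mathbb P)}\le c_{k,T}/m.$$
Letting first $n$ and then $m$ tend to infinity proves (E3). ∎

## 5. Proof of pathwise uniqueness of Theorem 1

We show that every energy solution has the expansion found in Section 4.

**Lemma 11.** *If $\omega$ is an energy solution and $f\in L^2(\mu)$, then*
$$f(\omega(t))=P_tf(\omega(0))+\int_0^t\nabla P_{t-s}f(\omega(s))\cdot dW(s). \tag{5.1}$$

*Proof. I Step. A chain rule.* Let $v_s$ be a finite sum of polynomials with coefficients in $H^1(0,t)$. Put
$$y_k^n(s)=\omega_k(s)-\mathcal A_k(s)+\int_0^sB_k^n(\omega(r))\,dr.$$
This is a semimartingale satisfying
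$$dy_k^n=\big(-|k|^2\omega_k+B_k^n(\omega)\big)\,ds+\sqrt2\,|k|\,dW_k.$$
By (E2) and (1.6), $y_k^n(s)-\omega_k(s)=O(1/n)$ in $L^2(\mathbb P)$, uniformly for $s\le t$.

By (E1) and the equivalence of Gaussian moments for quadratic polynomials, $B_k^n(\omega(s))=O(\sqrt{\log(n+1)})$ in every $L^r(\mathbb P)$ with $r<\infty$. By (E1) and (E3), $\mathcal A_k(s)$ is bounded in these spaces. Interpolation therefore gives $y_k^n-\omega_k=O(n^{-\kappa})$ in $L^r(\mathbb P)$, for some $\kappa=\kappa(r)>0$.

Apply Itô's formula to $v_s(y^n(s))$. Then replace $y^n$ by $\omega$ in the arguments of $v$ and its derivatives. By Hölder's inequality, the error is $O(n^{-\kappa}\sqrt{\log(n+1)})$ in $L^2(\mathbb P)$, for some $\kappa>0$. Thus
$$v_t(\omega(t))-v_0(\omega(0))-\int_0^t\nabla v_s(\omega(s))\cdot dW(s)=\lim_n\int_0^t(\partial_s+L_0+G^n)v_s(\omega(s))\,ds. \tag{5.2}$$
By (E2) and Proposition 4(i), the mean square of the right side is at most
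$$c_t\int_0^t\|(\partial_s+L_0+G)v_s\|_{-1}^2\,ds. \tag{5.3}$$

*II Step. Approximation.* Suppose first that $f$ is a polynomial. Let $\Pi_m$ be the orthogonal projection onto polynomials of degree at most $m$ in the modes $|k|\le m$. It converges strongly to the identity in $L^2(\mu)$, $\mathcal H^{\pm1}$ and $\mathcal H_*$.

Use $v_s=\Pi_mP_{t-s}f$ in (5.2). By Proposition 4, (5.3) tends to zero as $m\to\infty$. By (E1), the left side of (5.2) converges to the difference of the two sides of (5.1). The general case follows by density, using (E1) and (1.8). ∎

**Proof of Theorem 1(ii).** Let $\omega$ be any energy solution and $f$ a real polynomial. Iterating (5.1) gives
$$f(\omega(t))=\sum_{m<r}I_m+\int_{\Delta_r}F_r(\omega(s_1))\,dW(s_1)\cdots dW(s_r).$$
By (E1) and (4.2), the mean square of the last term is at most $c_{f,t}/r$. Hence $f(\omega(t))=\sum_mI_m$, and the right side depends only on $(\omega(0),W)$.

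Any two energy solutions with the same datum and noise therefore agree almost surely at each time. Their coordinates are continuous, so they are indistinguishable. ∎

## 6. Synchronisation

The decay in (3.8) shows that the solution forgets its initial datum along the realisation of the noise.

**Theorem 12.** *Let $\beta\le\beta_0$. Let $x,x'$ and $W$ be independent, with $x,x'\sim\mu$. The corresponding solutions satisfy*
$$\mathbb E|\omega_k(t,x)-\omega_k(t,x')|^2\le c_k\,e^{-t}.$$
*If $W$ is two-sided, consider the solution started from $x$ at time $-t$. Each coordinate of its value at time $0$ converges in $L^2(\mathbb P)$ as $t\to\infty$, and the limit is a function of $W$ alone.*

*Proof.* The Gaussian Poincaré inequality and (3.8) give
$$\mathbb E|\phi_t(x)-\phi_t(x')|^2=2\,\mathbb E\operatorname{Var}_\mu(\phi_t)\le2\int\sum_k\mathbb E|D_k\phi_t|^2\,d\mu\le2c_f\,e^{-t}.$$
Take the real and imaginary parts of $x_k$ for $f$, and let $n\to\infty$. This proves the first assertion.

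For $s\ge t$, the Galerkin solution started from $x$ at time $-s$ has law $\mu$ at time $-t$. Its value at that time is independent of $x'$ and of the later noise. The same estimate therefore compares it at time $0$ with the solution started from $x'$ at time $-t$. This bound passes to the limit in $n$.

Both families are consequently Cauchy and have the same limit. That limit is a function of $(x,W)$ and also a function of $(x',W)$. By independence, it is a function of $W$. ∎
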